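\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\setlist{nosep}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\sub}[1]{\smallskip\noindent$\hookrightarrow$ \textbf{#1}}

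\title{Decidability of equations in free-by-cyclic groups\\ and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Hilbert's tenth problem has a positive solution in every finitely generated free-by-cyclic group: there is an algorithm that decides whether a finite system of equations and inequations has a solution. The same holds for fundamental groups of graph manifolds and mixed $3$-manifolds, and for all knot groups. More generally, when the system involves powers $g^m$ with unknown integer exponents, the exponents for which it has a solution form a computable semilinear set. We prove combination theorems for this stronger property, for acylindrical splittings and for relatively hyperbolic groups. They reduce the free-by-cyclic case to that of a monodromy of finite order.
\end{abstract}

\setcounter{tocdepth}{1}
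\tableofcontents

\section{Introduction}

Many basic questions about a group ask whether an equation can be solved. The conjugacy problem concerns the equation $xgx^{-1}=h$, a centraliser is the set of solutions of $xg=gx$, and a homomorphism from a finitely presented group is a solution of its defining relations. The \emph{Diophantine problem} in a finitely generated group $G$, which is the analogue of Hilbert's tenth problem, asks for an algorithm that decides whether a finite system of equations with coefficients in $G$ has a solution. If the algorithm also accepts inequations, one says that $G$ has \emph{decidable existential theory}.

Makanin found such algorithms for free groups \cite{Mak82,Mak84}, and they have since been extended to hyperbolic groups. This paper is about \emph{free-by-cyclic groups}: the groups $M=F\rtimes_\varphi\ZZ$, where $F$ is a free group of finite rank and $\varphi\in\Aut(F)$. They are a principal tool in the study of individual automorphisms of $F$, most recently in the proof by Andrew, Guerch, Horbez and Wade that centralisers in $\Out(F)$ are of type VF \cite{AGHW}. Their Diophantine problem was open, even for the automorphism $a\mapsto ab$, $b\mapsto b$ of the free group of rank two (see \cite{CGL}). We solve it for every automorphism.

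\begin{thm}\label{theo:fbyz}
Every free-by-cyclic group has decidable existential theory.
\end{thm}

For example, given a finitely presented group, one can decide whether it has a homomorphism to $M$ with non-abelian image. One can also decide whether some endomorphism of $M$ sends one given tuple to another, and compute commutator length in $M$.

The proof also describes all the relations that hold along orbits of an automorphism. A subset of $\ZZ^k$ is \emph{semilinear} if it is a finite union of translates of finitely generated submonoids.

\begin{thm}\label{theo:orbits}
Let $\varphi\in\Aut(F)$. For all $u_1,\dots,u_k\in F$ and every word $w$ in $k$ variables with coefficients in $F$, the set
\[\{(m_1,\dots,m_k)\in\ZZ^k \mid w(\varphi^{m_1}(u_1),\dots,\varphi^{m_k}(u_k))=1\}\]
is semilinear, and can be computed from $w,u_1,\dots,u_k$.
\end{thm}

Our methods apply equally to $3$-manifold groups, for which the Diophantine problem is raised in \cite{AFW}.

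\begin{thm}\label{theo:3m}
Let $N$ be a compact connected orientable $3$-manifold with empty or toroidal boundary. Assume that no prime summand of $N$ is a closed manifold modelled on $\mathrm{Nil}$, $\mathrm{Sol}$, $\mathbb{H}^2\times\mathbb{R}$ or $\widetilde{\mathrm{SL}}_2$. Then $\pi_1(N)$ has decidable existential theory.
\end{thm}

This covers all irreducible manifolds of this kind that are not geometric, and all knot groups. Some exception is needed, since the Heisenberg group has undecidable Diophantine problem \cite{DLS}. For the last two geometries, equations are decidable by a theorem of Liang \cite{Lia} when the fibre is central. We do not know what happens for $\mathrm{Sol}$.

\begin{rk}\label{rk:scope}
Theorem~\ref{theo:fbyz} remains true for finitely generated groups $F\rtimes\ZZ$ with $F$ free of infinite rank, see Section~\ref{sec:extensions}. In all our statements the group is fixed and the input is the system: we do not prove that the algorithm can be computed from $\varphi$. The unknowns range over the whole group $M$, and we make no claim about unknowns constrained to lie in $F$.
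\end{rk}

\subsection{Some history}

\paragraph*{1 -- Equations in groups.}
Most positive results for groups with non-abelian free subgroups are obtained by reduction to equations between words.

\sub{Negative curvature.} Rips and Sela introduced canonical representatives in order to lift equations from a torsion-free hyperbolic group to a free group \cite{RS}. Inequations were added by Sela \cite{Sel} and Dahmani \cite{Dah}, and torsion by Dahmani--Guirardel \cite{DG}. For a torsion-free relatively hyperbolic group, Dahmani \cite{Dah} reduced the Diophantine problem to that of the parabolic subgroups, and he treated inequations when these are virtually abelian.

\sub{Splittings.} The existential theory is decidable in right-angled Artin groups \cite{DM}. Its decidability passes to free products \cite{DL} and to amalgams and HNN extensions over finite subgroups \cite{LS}. The splittings needed here have infinite edge groups, which are in general not malnormal.

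\sub{Unknown exponents.} For equations whose only unknowns are integer exponents, Lohrey proved that solution sets are effectively semilinear in hyperbolic groups \cite{Loh}. Figelius, Lohrey and Zetzsche showed that this property is stable under several group constructions \cite{FLZ}.

\paragraph*{2 -- Equations in free-by-cyclic groups.}
The conjugacy problem in $M$ was solved by Bogopolski, Martino, Maslakova and Ventura \cite{BMMV}. They used Brinkmann's algorithms for detecting orbits of $\varphi$ \cite{Bri10}, which include the case $\varphi^m(u)=v$ of Theorem~\ref{theo:orbits}. The group $M$ is now also known to be conjugacy separable \cite{DHKT} and equationally Noetherian \cite{KV}. What was known about arbitrary systems depends on the growth of $\varphi$.

\sub{Exponential growth.} If $\varphi$ is atoroidal, then $M$ is hyperbolic \cite{Bri00} and the results above apply. In general, $M$ is hyperbolic relative to free-by-cyclic subgroups with polynomially-growing monodromy \cite{GL,DLi,Gho}. So \cite{Dah} applies when these are virtually abelian.

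\sub{Polynomial growth.} If the outer class of $\varphi$ has finite order, then $M$ is virtually $F\times\ZZ$, and is covered by work of Ciobanu, Holt and Rees \cite{CHR}. Ciobanu, Gray and Levine \cite{CGL} study equations with constraints in some free-by-cyclic groups. They show that constraints on the images of the unknowns in the abelianisation can make the problem undecidable, and they note that the unconstrained problem is open for the rank two example above.

\subsection{From equations to exponents: main theorem}

A free-by-cyclic group with polynomially-growing monodromy is assembled from simpler ones by repeatedly gluing along copies of $\ZZ$ and $\ZZ^2$. An equation in the whole group gives rise to equations in the pieces, which are coupled by linear relations between exponents of elements of the edge groups. Knowing how to solve equations in each piece is therefore not enough. We need to know for which exponents they can be solved.

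A \emph{system} over a finitely generated group $G$ is a finite Boolean combination $\Sigma$ of equations $w=1$. Here $w$ is a product of \emph{unknowns} $x_j^{\pm1}$, \emph{coefficients} $g\in G$, and \emph{powers} $g^{m_i}$, where $g\in G$ is given and $m_1,\dots,m_k$ are integer \emph{parameters}. The \emph{exponent set} of $\Sigma$ is
\[E(\Sigma)=\{m\in\ZZ^k\mid \Sigma\text{ has a solution in $G$ for the value $m$ of the parameters}\}.\]
In this paper, we call $G$ \emph{tame} if $E(\Sigma)$ is always semilinear, and there is an algorithm that computes it from $\Sigma$. The case $k=0$ says that $G$ has decidable existential theory.

\begin{thm}\label{theo:main}
Every free-by-cyclic group is tame.
\end{thm}

Theorems~\ref{theo:fbyz} and~\ref{theo:orbits} correspond to systems without parameters and to systems without unknowns.

\subsection{Combination theorems and proof strategy}

Theorem~\ref{theo:main} rests on two general statements. The first uses a mild condition on subgroups, \emph{detectability}, which says that non-membership can be expressed existentially (Definition~\ref{def:detectable}). It holds for an abelian subgroup as soon as its centraliser and the centre of that centraliser are finitely generated.

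\begin{thm}\label{theo:tree}
Let $G$ be a group acting on a tree, cocompactly and without inversions. Assume that
\begin{itemize}
\item for some $k\ge1$, every segment of length $k$ has trivial pointwise stabiliser;
\item vertex stabilisers are tame;
\item every edge stabiliser is finitely generated abelian, and is detectable in the two adjacent vertex stabilisers.
\end{itemize}
Then $G$ is tame.
\end{thm}

\begin{thm}\label{theo:relhyp}
A finitely generated torsion-free group that is hyperbolic relative to finitely many tame subgroups is tame.
\end{thm}

Theorem~\ref{theo:relhyp} reduces Theorem~\ref{theo:main} to polynomial growth. We then apply Theorem~\ref{theo:tree} to the acylindrical trees of \cite{AGHW} and argue by induction on the degree. It matters that $M$ itself acts on these trees, and not just a finite-index subgroup: we know of no general way to pass tameness to a finite extension.

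\paragraph*{On the proofs.} There are three main steps.

\sub{Step 1} (see Sections~\ref{sec:words} and~\ref{sec:finite-order}). We show that exponent sets of word equations over a finite alphabet are effectively semilinear. Following an idea of Bulitko \cite{Bul} and Ko\'scielski--Pacholski \cite{KP}, we change the lengths of the long periodic subwords of a solution. This places the exponent set in a computable finite Boolean algebra, after which it is enough to test one point in each atom. The case of finite-order monodromy follows.

\sub{Step 2} (see Section~\ref{sec:coding}). We give a criterion for tameness. It asks for a way to write group elements as words over an infinite alphabet, whose letters belong to tame groups, so that the sides of a triangle cancel outside a bounded number of letters. As in the work of Diekert and Lohrey \cite{DL}, the other letters can then be replaced by finitely many default ones.

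\sub{Step 3} (see Sections~\ref{sec:trees} and~\ref{sec:relhyp}). We construct these words. In a graph of groups, a normal form requires a choice of coset representative at each edge. Acylindricity lets us make this choice equivariantly, by looking at a bounded number of neighbouring edges. In a relatively hyperbolic group we use canonical representatives in the sense of \cite{RS,Dah}. We give a short construction of these, in which the cylinders are level sets of visual metrics.

\paragraph*{Organisation of the paper.} Section~\ref{sec:background} collects background. Sections~\ref{sec:words} to~\ref{sec:relhyp} carry out the three steps above, and Section~\ref{sec:conclusion} deduces the results on free-by-cyclic groups. Fibres of infinite rank and $3$-manifolds are treated in Section~\ref{sec:extensions}.

\section{General background}\label{sec:background}

Elements of a finitely generated group are given to algorithms as words in a fixed generating set. Since the group is fixed, an algorithm may use any finite amount of information about it. We let $\NN=\{0,1,2,\dots\}$.

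\subsection{The structure of free-by-cyclic groups}

Let $M=F\rtimes_\varphi\ZZ$, a torsion-free group. The outer class of $\varphi$ is the \emph{monodromy}. It is \emph{polynomially growing of degree $d$} if $d$ is the least integer such that the length of every conjugacy class of $F$ is $O(n^d)$ under the $n$-th iterate. Degree $0$ is equivalent to having finite order in $\Out(F)$.

\begin{thm}[{\cite{GL,DLi,Gho}, see \cite[Theorem~2.2]{AGHW}}]\label{thm:fbyz-relhyp}
The group $M$ is hyperbolic relative to a finite, possibly empty, family of free-by-cyclic subgroups with polynomially-growing monodromy.
\end{thm}

\begin{thm}[Andrew--Guerch--Horbez--Wade]\label{thm:aghw}\leavevmode
\begin{enumerate}
\item \emph{\cite[Proposition~2.5]{AGHW}} If the monodromy has finite order, then the centre $Z(M)$ is non-trivial and $M/Z(M)$ is virtually free.
\item \emph{\cite[Corollary~6.6 and Proposition~6.7]{AGHW}} If the monodromy is polynomially growing of degree $d\ge1$, then $M$ acts on a tree, cocompactly and without inversions, so that all sufficiently long segments have trivial pointwise stabiliser. Edge stabilisers are isomorphic to $\ZZ$ or $\ZZ^2$. Each vertex stabiliser is finitely generated and virtually abelian, or is free-by-cyclic with polynomially-growing monodromy of degree less than $d$.
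\item \emph{\cite[Lemma~9.4]{AGHW}} If $\{1\}\ne C\subseteq H\subseteq M$ are subgroups and $H$ is finitely generated, then the centraliser of $C$ in $H$ is trivial or is free-by-cyclic with finite-order monodromy.
\end{enumerate}
\end{thm}

The tree in the second assertion is the limiting tree of the monodromy, subdivided at the midpoints of inverted edges. We have used that a slender subgroup of $M$ meets $F$ in a cyclic group, and is therefore virtually abelian.

\subsection{Semilinear sets and mixed formulas}

The semilinear sets are exactly the sets definable in Presburger arithmetic $(\ZZ,+,<)$, and one can pass effectively between the two descriptions \cite{GS}. In particular, they are effectively closed under Boolean operations and projections, and one can decide whether such a set is empty.

Fix tame groups $H_1,\dots,H_r$, and consider variables each of which ranges over $\ZZ$ or over one of the $H_j$. A \emph{mixed formula} is obtained by means of $\wedge$, $\vee$ and $\exists$ from
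\begin{itemize}
\item Presburger formulas in the integer variables, and
\item equations and inequations over a single group $H_j$, whose parameters are integer variables.
\end{itemize}
By taking disjunctions, we can also allow a variable to range over a finite disjoint union of copies of the groups $H_j$.

\begin{lemma}\label{lem:mixed}
A mixed formula whose free variables are all integers defines a semilinear set, which can be computed from the formula.
\end{lemma}

\begin{proof}
Move the existential quantifiers to the front and distribute conjunctions over disjunctions. Each resulting conjunction consists of a Presburger formula and one system over each $H_j$. These systems have no unknowns in common, only parameters. So we may replace each of them by its exponent set, and we obtain a Presburger formula.
\end{proof}

If $C=\langle c_1,\dots,c_s\rangle$ is an abelian subgroup of a tame group, then $h\in C$ is expressed by the mixed formula $\exists m\ (h=c_1^{m_1}\cdots c_s^{m_s})$.

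\begin{defn}\label{def:detectable}
A subgroup $C$ of a tame group $H$ is \emph{detectable} if the condition $h\notin C$ is expressed by a mixed formula.
\end{defn}

The trivial subgroup is always detectable.

\begin{lemma}\label{lem:detectable}
Let $C$ be an abelian subgroup of a tame group $H$. If the centraliser $Z$ of $C$ and the centre $A$ of $Z$ are finitely generated, then $C$ is detectable.
\end{lemma}

\begin{proof}
We have $C\subseteq A\subseteq Z$, and $A$ is the set of elements of $H$ that commute with the generators of $Z$. Let $a_1,\dots,a_s$ generate $A$, and let $L\subseteq\ZZ^s$ be the preimage of $C$. Then $h\notin C$ if and only if $h$ fails to commute with some generator of $Z$, or $h=a_1^{m_1}\cdots a_s^{m_s}$ for some $m\notin L$.
\end{proof}

\subsection{Triangular systems}\label{sec:triangular}

A system is \emph{triangular} if it is a conjunction of conditions of the following forms, where $x,y,z$ are unknowns:
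\[\text{(i) } xy=z;\qquad\text{(ii) } x=g^{m_i};\qquad\text{(iii) } x\ne1.\]
To prove that a group is tame, it suffices to consider triangular systems. Indeed, a disjunction of systems gives a union of exponent sets. A coefficient $g$, including $g=1$, can be replaced by $g^{m_0}$, where $m_0$ is a new parameter that is set to $1$ at the end. Finally, one introduces new unknowns for the inverses, the powers and the initial subwords that occur.

\section{Word equations with exponents}\label{sec:words}

Let $\cala$ be a finite alphabet, and let $\cala^*$ be the free monoid on $\cala$. A \emph{word system} has finitely many unknowns in $\cala^*$ and parameters $m_1,\dots,m_k\in\NN$. It is a finite conjunction of conditions of the following forms:
\begin{enumerate}[label=(W\arabic*)]
\item $X=YZ$;
\item $X=\sigma(Y)$, where $\sigma$ is reversal or is induced by a permutation of $\cala$;
\item $X$ belongs to a given regular language;
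\item $X=u^{m_i}$, where $u\in\cala^*$ is given.
\end{enumerate}
Constants are a special case of (W3), and longer products can be written with auxiliary unknowns. The exponent set is defined as before.

\begin{prop}\label{prop:words}
The exponent set of a word system is semilinear, and can be computed from the alphabet and the system.
\end{prop}

We rely on the following extension of Makanin's theorem. A \emph{twisted equation} is one in which given automorphisms may be applied to the unknowns.

\begin{thm}[Dahmani--Guirardel {\cite[Theorem~2]{DG}}]\label{thm:dg}
There is an algorithm whose input is a basis of a free group, a finite group of automorphisms, and a finite system of equations twisted by these automorphisms, with each unknown constrained to lie in a rational subset, and which decides whether there is a solution.
\end{thm}

Regular languages of positive words are rational subsets of the free group on $\cala$. The reverse of a positive word $Y$ is $\iota(Y)^{-1}$, where $\iota$ is the automorphism inverting every letter. So Theorem~\ref{thm:dg} decides whether a \emph{given} $m\in\NN^k$ belongs to the exponent set of a word system.

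\subsection{Resizing periodic subwords}

Fix a word system. Compute a homomorphism $\mu$ from $\cala^*$ to a finite monoid that recognises all the languages in (W3), and $N\ge1$ such that every $N$-th power in this monoid is idempotent. Let $P\ge1$ be a common multiple of the lengths of the non-empty words $u$ in (W4). Set $Q=PN$ and $L=Q+2P$.

A word has \emph{period} $P$ if any two of its letters at distance $P$ are equal. A \emph{run} of a word $w$ is a maximal interval of positions on which $w$ has period $P$. If two intervals with period $P$ share $P$ positions, then their union has period $P$. Hence distinct runs share fewer than $P$ positions. A run is \emph{long} if its length is at least $L$, and its \emph{core} is then obtained by removing its first $P$ and last $P$ positions. The core of a long run is disjoint from all other runs.

A \emph{resizing} is a function $f:\NN\to\NN$ such that $f(\ell)=\ell$ for $\ell<L$, while $f(\ell)\ge L$ and $f(\ell)\equiv\ell\pmod Q$ for $\ell\ge L$. Given $w\in\cala^*$, we form $\hat f(w)$ as follows. For each long run, of length $\ell$ say, replace its core by the word of period $P$ and length $f(\ell)-2P$ that has the same first $P$ letters. This word also has the same last $P$ letters as the core.

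\begin{lemma}\label{lem:resize}
Let $f$ be a resizing.
\begin{enumerate}
\item The map $\hat f$ commutes with reversal and with permutations of $\cala$, and $\mu\circ\hat f=\mu$.
\item If $u$ occurs in \emph{(W4)} and $f(m|u|)=m'|u|$, then $\hat f(u^m)=u^{m'}$.
\item Let $y,z\in\cala^*$. At most two long runs of $yz$ meet both $y$ and $z$. Suppose that for each of them, the lengths $s$ and $t$ of its parts in $y$ and $z$ satisfy $f(s+t)=f(s)+f(t)$. Then $\hat f(yz)=\hat f(y)\hat f(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Assertion 1.} The definition of $\hat f$ is symmetric and does not depend on the names of the letters. A core has the form $v^av'$, where $|v|=P$, $a\ge N$, and $v'$ is a proper prefix of $v$. It is replaced by $v^{a'}v'$ with $a'\ge N$ and $a'\equiv a\pmod N$, and $\mu(v)^a=\mu(v)^{a'}$.

\textbf{Assertion 2.} The word $u^m$ has period $P$, so it consists of a single run.

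\textbf{Assertion 3.} Call a long run of $yz$ \emph{crossing} if it meets both $y$ and $z$. A crossing run contains the last $P$ positions of $y$ or the first $P$ positions of $z$, so there are at most two. If one of its two parts has length at least $P$, then this part is a run of $y$ or of $z$. Therefore the long runs of $y$ and of $z$ are the non-crossing long runs of $yz$, together with those parts of crossing runs that have length at least $L$.

The non-crossing long runs are modified in the same way in $\hat f(yz)$ and in $\hat f(y)\hat f(z)$. In both words, a crossing run is modified by inserting or deleting whole periods inside its core. The result depends only on its new length, which is $f(s+t)$ in the first word and $f(s)+f(t)$ in the second.
\end{proof}

\subsection{Computing the exponent set}

\begin{proof}[Proof of Proposition~\ref{prop:words}]
Let $E$ be the exponent set. To a solution with parameters $m$ we associate a tuple $n\in\NN^r$, where $r$ depends only on the system. It lists
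\begin{itemize}
\item the number $m_i|u|$ for each condition (W4);
\item two triples $(s,t,s+t)$ for each condition (W1), given by the runs in Lemma~\ref{lem:resize}(3). We use $(0,0,0)$ when such a run is absent.
\end{itemize}

Say that $n,n'\in\NN^r$ are \emph{equivalent} if they satisfy the same relations of the forms $n_a=n_b$ and $n_a+n_b=n_c$, and if for every $a$ we have $\min(n_a,L)=\min(n'_a,L)$ and $n_a\equiv n'_a\pmod Q$. There are finitely many equivalence classes, and they are computable semilinear sets. For a class $\tau$, let $E_\tau$ be the set of all $m'\in\NN^k$ for which some $n'\in\tau$ has the numbers $m'_i|u|$ as its (W4)-coordinates. This is again a computable semilinear set.

Suppose that $n\in\tau$ comes from a solution with parameters $m$. Then $m\in E_\tau$, and we claim that $E_\tau\subseteq E$. Let $m'\in E_\tau$, with associated tuple $n'$. Set $f(n_a)=n'_a$ for all $a$, and $f(\ell)=\ell$ for all other $\ell$. As $n$ and $n'$ are equivalent, $f$ is a well-defined resizing, and it is additive on the listed triples. By Lemma~\ref{lem:resize}, applying $\hat f$ to our solution gives a solution with parameters $m'$. This proves the claim.

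Thus $E$ is a union of some of the sets $E_\tau$. It is therefore a union of atoms of the finite Boolean algebra that they generate. Compute these atoms, pick a point in each, and use Theorem~\ref{thm:dg} to decide which of these points belong to $E$.
\end{proof}

\section{Finite-order monodromy}\label{sec:finite-order}

The following statement is the base case for both free-by-cyclic groups and $3$-manifold groups.

\begin{prop}\label{prop:product}
Let $V$ be a virtually free group and $A$ a virtually abelian group, both finitely generated. Then every finite-index subgroup $G$ of $V\times A$ is tame.
\end{prop}

\begin{proof}
Choose normal subgroups of finite index $V_0\subseteq V$ and $A_0\subseteq A$, with $V_0$ free, $A_0$ free abelian and $V_0\times A_0\subseteq G$. Let $n$ be a common multiple of their indices.

Consider a triangular system over $G$. We split it into finitely many cases by fixing the coset of each unknown modulo $V_0\times A_0$, by choosing for each inequation the factor in which it holds, and by writing each parameter as $m_i=\pm nm'_i+r_i$ with a fixed sign, a fixed $r_i\in\{0,\dots,n-1\}$ and $m'_i\in\NN$. We also fix which $m'_i$ are zero. A power $g^{m_i}$ becomes $h^{m'_i}g^{r_i}$, with $h=g^{\pm n}\in V_0\times A_0$. Each case consists of a system over $A$ and a system over $V$, with prescribed cosets, that share only their parameters. It suffices to compute the exponent set of each.

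\sub{The factor $A$.} Write each unknown as an unknown element of $A_0$ times a fixed coset representative. All conditions become linear equations and inequations in these elements of $A_0$ and in the $m'_i$. So they form a Presburger formula.

\sub{The factor $V$.} Let $V$ act on a tree $T$, cocompactly, without inversions and with finite stabilisers, and let $o$ be a vertex. Then $V_0$ acts freely, and $V/V_0$ acts on the finite graph $\Gamma=T/V_0$. Let $\cala$ be the set of oriented edges of $\Gamma$, and write $\overline B$ for the reverse of a path $B$. For $x\in V$, let $[x]$ be its image in $V/V_0$, and let $p(x)\in\cala^*$ be the projection of the segment $[o,xo]$. For each $q\in V/V_0$, the map $p$ is a bijection from the coset $q$ to the set of reduced paths from the image of $o$ to its translate by $q$. This set is a regular language.

The equation $xy=z$ holds if and only if $[x][y]=[z]$ and there are words $B_1,B_2,B_3$ with
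\[p(x)=B_1B_2,\qquad [x]\cdot p(y)=\overline{B_2}B_3,\qquad p(z)=B_1B_3.\]
We have $x\ne1$ if and only if $[x]\ne1$ or $p(x)$ is non-empty. Finally, for $h\in V_0$, write $p(h)=Bu\overline B$ with $u$ cyclically reduced. Then $p(h^{m'})=Bu^{m'}\overline B$ for all $m'\ge1$. Since the cosets are prescribed, we have obtained a word system, and Proposition~\ref{prop:words} applies.
\end{proof}

\begin{cor}\label{cor:finite-order}
Finitely generated virtually abelian groups are tame. So are free-by-cyclic groups with finite-order monodromy.
\end{cor}

\begin{proof}
The first assertion is the case $V=\{1\}$. For the second, we may assume that $F$ is non-abelian, so that $Z(M)\cap F=\{1\}$. The map $M\to M/Z(M)\times M/F$ is then injective. Its image projects onto the first factor and, by Theorem~\ref{thm:aghw}(1), meets the second factor $\ZZ$ non-trivially. So it has finite index, and the first factor is virtually free.
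\end{proof}

\section{Coding group elements by words}\label{sec:coding}

\subsection{A criterion for tameness}

Let $G$ be a finitely generated group. An \emph{alphabet for $G$} is a set $\cala$, which is a finite disjoint union of copies of tame groups, together with
\begin{itemize}
\item an involution $a\mapsto\overline a$, extended to words by $\overline{a_1\cdots a_\ell}=\overline{a_\ell}\cdots\overline{a_1}$;
\item a homomorphism $\pi:\cala^*\to G$, called the \emph{value}, with $\pi(\overline a)=\pi(a)^{-1}$;
\item a partition of $\cala$ into finitely many \emph{types}, which are permuted by the involution.
\end{itemize}
The type of a word is the sequence of the types of its letters. Note that $\cala^*$ is a free monoid: adjacent letters are never multiplied together.

\begin{defn}\label{def:coding}
A \emph{coding} of $G$ consists of an alphabet for $G$ and a family of maps $c:G\to\cala^*$ with $\pi\circ c=\mathrm{id}$, called \emph{codes}, with the following properties.
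\begin{enumerate}[label=(C\arabic*)]
\item (Short relations.) Each type, and the graph of the involution, are defined by mixed formulas. Given $\ell\ge0$ and $g\in G$, one can compute a mixed formula in $a_1,\dots,a_\ell\in\cala$ and $m\in\ZZ$ expressing that $\pi(a_1\cdots a_\ell)=g^m$.
\item (Non-triviality.) There is a regular language $\calr$ over the set of types such that every word with type in $\calr$ has non-trivial value, and $c(x)$ has type in $\calr$ for every code $c$ and every $x\ne1$.
\item (Length.) Given $g\in G$, one can compute $\ell(g)$ such that $|c(g)|\le\ell(g)$ for every code $c$.
\item (Triangles.) Given $N$, one can compute $\kappa(N)$ with the following property. For any $N$ relations $xy=z$ between elements of $G$, there is a code $c$ such that for each of them
\[c(x)=AUB,\qquad c(y)=\overline BVC,\qquad c(z)=AWC\]
for some words $A,B,C,U,V,W$ with $|U|,|V|,|W|\le\kappa(N)$.
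\end{enumerate}
\end{defn}

The codes themselves are not required to be computable.

\begin{thm}\label{thm:criterion}
A group that has a coding is tame.
\end{thm}

\subsection{Lifting solutions}

Fix a coding of $G$ and a triangular system $\Sigma$. Let $N$ be the number of its conditions of form (i) plus twice the number of its conditions of form (ii). Choose $K\ge\kappa(N)$ such that $K\ge\kappa(N)+\ell(g)$ for every $g$ occurring in a condition (ii).

A \emph{lifted solution} with parameters $m$ assigns words $X,Y,Z,\ldots\in\cala^*$ to the unknowns $x,y,z,\dots$, in such a way that the following hold.
\begin{enumerate}[label=(\roman*$'$)]
\item For each condition $xy=z$, there are words $A,B,C$, and words $U,V,W$ of length at most $2K$, with
\[X=AUB,\quad Y=\overline BVC,\quad Z=AWC,\qquad\pi(UV\overline W)=1.\]
\item For each condition $x=g^{m_i}$, there are words $P,R,Q$ of length at most $2K$, and numbers $n\in\NN$ and $\epsilon\in\{-1,0,1\}$, with
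\[X=PR^nQ,\qquad\pi(PR\overline P)=g^\epsilon,\quad\pi(PQ)=g^{m_i-\epsilon n}.\]
\item For each condition $x\ne1$, the type of $X$ belongs to $\calr$.
\end{enumerate}

\begin{lemma}\label{lem:lift}
We have $m\in E(\Sigma)$ if and only if there is a lifted solution with parameters $m$.
\end{lemma}

\begin{proof}
The values of a lifted solution form a solution of $\Sigma$. For (ii$'$), this is because $\pi(PR^nQ)=\pi(PR\overline P)^n\pi(PQ)$.

Conversely, take a solution of $\Sigma$. Apply (C4) to its relations (i), together with the two relations $gx=y$ and $xg=y$ for each condition $x=g^{m_i}$, where $y=g^{m_i+1}$. Let $c$ be the resulting code, and assign $c(x)$ to each unknown $x$. Then (i$'$) and (iii$'$) hold.

We prove (ii$'$). If $|c(x)|\le2K$, take $Q=c(x)$, with $P$ and $R$ empty and $n=\epsilon=0$. Assume now that $|c(x)|>2K$. Then $g\ne1$, as otherwise $x=g$ and $|c(x)|\le K$. Since $|c(g)|\le\ell(g)$, the relation $gx=y$ gives
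\[c(x)=P_1C,\qquad c(y)=P_2C,\qquad |P_1|,|P_2|\le K.\]
It follows that $\pi(P_2)=g\,\pi(P_1)$, so $P_1\ne P_2$. Likewise, the relation $xg=y$ shows that $c(x)$ and $c(y)$ have a common prefix $A$ with $|A|\ge|c(x)|-K>K$.

Both $P_1$ and $P_2$ are prefixes of $A$. Write the shorter one as $P$ and the longer one as $PR$, so that $\pi(PR\overline P)=g^\epsilon$ with $\epsilon=\pm1$. Write $A=PA'$. Then $A'$ is a prefix of both $C$ and $RC$. Hence it is a prefix of $RA'$, and therefore of a power of $R$. This gives $c(x)=PR^nQ$ with $|Q|<|R|+K\le2K$. Taking values yields $\pi(PQ)=g^{m_i-\epsilon n}$.
\end{proof}

\subsection{Passing to a finite alphabet}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
In each type choose one letter, fixed by the involution if the type contains such a letter. Let $\cala_0$ be the finite set of the chosen letters and their images under the involution. By treating each pair $\{a,\overline a\}$ separately, we obtain a map $\cala\to\cala_0$ that preserves types and commutes with the involution.

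Call the words $U,V,W,P,R,Q$ in (i$'$) and (ii$'$) the \emph{short words}. A \emph{pattern} consists of
\begin{itemize}
\item a finite set $\calb_1$ with an involution, and an equivariant assignment of types to its elements;
\item a word over $\calb_1$ of length at most $2K$ for each short word, such that every orbit of the involution on $\calb_1$ is used;
\item a value of $\epsilon$ for each condition (ii).
\end{itemize}
Up to renaming letters there are finitely many patterns, and we can list them.

Fix a pattern, and let $\calb=\calb_1\sqcup\cala_0$. The equalities between words in (i$'$) and (ii$'$), together with the conditions (iii$'$), define a word system $\calw$ over the finite alphabet $\calb$. The short words are constants in $\calw$, and its parameters are the exponents in (ii$'$), which we collect in a tuple $n$. Let $\Phi(m,n)$ be the statement that there is a map $\calb_1\to\cala$, preserving types and commuting with the involutions, under which the short words satisfy the conditions on values in (i$'$) and (ii$'$). By (C1), this is a computable mixed formula.

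We claim that $m\in E(\Sigma)$ if and only if, for some pattern, there is $n\in E(\calw)$ such that $\Phi(m,n)$ holds. In view of Proposition~\ref{prop:words} and Lemma~\ref{lem:mixed}, this will prove the theorem.

Given a lifted solution, let $\calb_1\subseteq\cala$ consist of the letters of its short words and their images under the involution. This defines a pattern, and the inclusion of $\calb_1$ shows that $\Phi(m,n)$ holds. Map $\cala$ to $\calb$ by the identity on $\calb_1$ and by the above map to $\cala_0$ elsewhere. This preserves types and commutes with the involutions, so it sends the lifted solution to a solution of $\calw$ with parameters $n$.

Conversely, take a solution of $\calw$ with parameters $n$, and a map $\calb_1\to\cala$ as in $\Phi(m,n)$. Extend this map to $\calb$ by the inclusion of $\cala_0$. It sends the solution of $\calw$ to a lifted solution with parameters $m$. The claim now follows from Lemma~\ref{lem:lift}.
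\end{proof}

\section{Acylindrical actions on trees}\label{sec:trees}

In this section we prove Theorem~\ref{theo:tree}, by constructing a coding with a single code.

\subsection{The alphabet}

We use the standard description of a graph of groups \cite{Ser}. The quotient graph has vertex groups $G_v$, edge groups $G_e=G_{\overline e}$, and injections $\alpha_e:G_e\to G_{o(e)}$, where $o(e)$ and $t(e)$ are the origin and terminus of $e$. The \emph{path group} is generated by the vertex groups and the oriented edges, subject to $\overline e=e^{-1}$ and $e\,\alpha_{\overline e}(a)\,\overline e=\alpha_e(a)$ for $a\in G_e$. A \emph{path} of length $l$ is a word
\[h_0e_1h_1\cdots e_lh_l,\]
where $e_1\cdots e_l$ is an edge path and each $h_i$ belongs to the group of the corresponding vertex. It is \emph{reduced} if it has no subword $eh\overline e$ with $h\in\alpha_{\overline e}(G_e)$. By the normal form theorem, a reduced path is non-trivial unless $l=0$ and $h_0=1$. We identify $G$ with the group of loops at a base vertex $v_0$.

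Let $\cala$ be the disjoint union of the groups $G_v$ and of the set of oriented edges, each edge being a copy of the trivial group. The involution inverts elements of vertex groups and reverses edges. Fix edge paths $q_v$ from $v_0$ to $v$, with $q_{v_0}$ trivial, and set
\[\pi(h)=q_vhq_v^{-1}\quad(h\in G_v),\qquad\pi(e)=q_{o(e)}\,e\,q_{t(e)}^{-1}.\]
The value of a loop at $v_0$ is then the element that it represents. Each edge forms a type. The type of $h\in G_v$ records $v$, whether $h=1$, and which of the subgroups $\alpha_e(G_e)$ with $o(e)=v$ contain $h$.

\begin{lemma}\label{lem:tree-short}
This alphabet satisfies \emph{(C1)}.
\end{lemma}

\begin{proof}
The types are defined by mixed formulas because the edge groups are finitely generated abelian and detectable. The graph of the involution is defined by equations.

We first show, by induction on $l$, that for a given edge loop $e_1\cdots e_l$ the relation $h_0e_1\cdots e_lh_l=1$ is a computable mixed formula in $h_0,\dots,h_l$. For $l=0$ it is an equation in a vertex group. For $l>0$, it holds if and only if there are an index $i$ with $e_{i+1}=\overline{e_i}$ and an element $a\in G_{e_i}$ such that $h_i=\alpha_{\overline{e_i}}(a)$, and the shorter loop obtained by replacing $h_{i-1}e_ih_ie_{i+1}h_{i+1}$ by the element $h_{i-1}\alpha_{e_i}(a)h_{i+1}$ is trivial. Writing $a$ as a product of powers of generators of $G_{e_i}$ turns this into a mixed formula.

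Once we fix which vertex group or edge each letter comes from, the value of a word $a_1\cdots a_\ell$ is represented by a loop with a known underlying edge path. Let $l$ be its length. Membership in edge groups is decidable, so we can cyclically reduce $g$. If $g$ is elliptic, this gives a path $u$ and an element $h$ of a vertex group with $g=uhu^{-1}$. The relation $\pi(a_1\cdots a_\ell)\,uh^{-m}u^{-1}=1$ is then of the kind just treated, with one entry equal to $h^{-m}$. If $g$ is hyperbolic, then $\pi(a_1\cdots a_\ell)=g^m$ forces $|m|\le l$, and we take a disjunction over these values of $m$.
\end{proof}

Let $\calr$ be the set of types of those reduced loops at $v_0$ for which $l\ge1$ or $h_0\ne1$. Whether a word is such a loop depends only on its type, and can be checked by a finite automaton. So $\calr$ is regular, and words with type in $\calr$ have non-trivial value.

\subsection{Choosing normal forms locally}

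Let $\Omega$ be the set of elements of the path group represented by paths starting at $v_0$. The vertices of the Bass--Serre tree $T$ are the cosets $\gamma G_v$, where $\gamma\in\Omega$ ends at $v$. A \emph{crossing} is a pair $(\gamma,e)$ where $\gamma\in\Omega$ ends at $o(e)$. It lies over the oriented edge of $T$ from $\gamma G_{o(e)}$ to $\gamma eG_{t(e)}$, and its \emph{reverse} is $(\gamma e,\overline e)$. Every oriented edge of $T$ has a crossing over it, and $G$ acts on crossings by left multiplication.

Given $x,y\in G$, let $\varepsilon_1\cdots\varepsilon_l$ be the segment of $T$ from $xG_{v_0}$ to $yG_{v_0}$. The \emph{window} of $\varepsilon_i$ consists of
\begin{itemize}
\item the oriented edge $\varepsilon_i$, and the segment formed by the edges $\varepsilon_j$ with $|j-i|\le k$;
\item the initial element $x$, if $i\le k$;
\item the terminal element $y$, if $i>l-k$.
\end{itemize}
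The group $G$ acts on the set of all windows, and exchanging $x$ and $y$ defines a reversal that commutes with this action.

A window contains an element of $G$ or a segment of length $2k+1$, so its stabiliser in $G$ is trivial. No element of $G$ sends a window to its reverse, since there are no inversions. Hence $G\times\ZZ/2\ZZ$ acts freely on the set of windows. We can therefore assign to each window a crossing over its distinguished edge, in a way that commutes with $G$ and with reversal.

Let $(\gamma_i,e_i)$ be the crossing assigned to the window of $\varepsilon_i$. We define $c(x,y)=h_0e_1h_1\cdots e_lh_l$, where
\[h_0=x^{-1}\gamma_1,\qquad h_i=(\gamma_ie_i)^{-1}\gamma_{i+1}\quad(0<i<l),\qquad h_l=(\gamma_le_l)^{-1}y.\]
When $l=0$, we let $c(x,y)$ be the single letter $x^{-1}y$. The word $c(x,y)$ is a loop at $v_0$ with value $x^{-1}y$. It is reduced because it follows a segment of $T$. By construction,
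\begin{equation}\label{eq:equivariance}
c(gx,gy)=c(x,y)\qquad\text{and}\qquad c(y,x)=\overline{c(x,y)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:tree}]
We check that $c(x):=c(1,x)$ defines a coding. Property (C1) is Lemma~\ref{lem:tree-short}. Property (C2) holds because $c(x)$ is a reduced loop, and (C3) holds because $|c(g)|=2d_T(G_{v_0},gG_{v_0})+1$.

For (C4), let $xy=z$, and consider the tripod in $T$ spanned by the vertices corresponding to $1$, $x$ and $z$. Let $s$ be the length of its leg at the first vertex. For $i\le s-k$, the $i$-th edges of the segments associated to $(1,x)$ and $(1,z)$ have the same window. So $c(1,x)$ and $c(1,z)$ have the common prefix $A=h_0e_1\cdots e_{s-k}$, which we take to be empty if $s\le k$. By \eqref{eq:equivariance}, the same argument applies to the other two legs, and $c(x,z)=c(y)$. This gives the decompositions in (C4), in which each of $U,V,W$ contains at most $2k$ edges. So we can take $\kappa(N)=4k+1$. Theorem~\ref{thm:criterion} shows that $G$ is tame.
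\end{proof}

\section{Relatively hyperbolic groups}\label{sec:relhyp}

In this section we prove Theorem~\ref{theo:relhyp}. Let $G$ be finitely generated, torsion free, and hyperbolic relative to tame subgroups $P_1,\dots,P_p$, which we may assume to be infinite. Set $P_0=\{1\}$.

Let $(\calx,d)$ be the cusped graph of Groves and Manning \cite{GM}. It is obtained from a Cayley graph of $G$ by attaching a combinatorial horoball along each coset $gP_j$ with $j\ge1$. We view $G$ as a set of vertices of $\calx$. The graph $\calx$ is locally finite and hyperbolic, so there is $\delta\ge0$ such that Gromov products satisfy
\[(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta.\]
For $j\ge1$, the group $P_j$ has a single limit point in $\partial\calx$. In other words,
\begin{equation}\label{eq:parabolic}
(h|h')_1\to\infty\quad\text{as $h,h'$ leave all finite subsets of $P_j$.}
\end{equation}

\subsection{Cylinders and slices}

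Fix a sufficiently small $\eta>0$. For vertices $v,x,y$ of $\calx$, let $\rho_v(x,y)$ be the infimum of $\sum_{i=1}^ne^{-\eta(x_{i-1}|x_i)_v}$ over all sequences of vertices $x=x_0,\dots,x_n=y$ with $n\ge1$. The function $\rho_v$ is symmetric and satisfies the triangle inequality, and the family $(\rho_v)$ is $G$-invariant. The usual estimate for visual metrics (see the proof of \cite[Proposition~III.H.3.21]{BH}) gives
\[\tfrac16e^{-\eta(x|y)_v}\le\rho_v(x,y)\le e^{-\eta(x|y)_v}.\]
For $\theta\in(\frac1{12},\frac16)$ and $x,y\in G$, define the \emph{cylinder}
\[\Cyl(x,y)=\{v\in G\mid\rho_v(x,y)>\theta\}.\]
Each value of $\theta$ will give one code. All the constants below are independent of $\theta$.

The cylinder contains every point of $G$ on a geodesic $[x,y]$. It is contained in the $r$-neighbourhood of every such geodesic, for some fixed integer $r\ge1$. Write $t(v)=d(x,v)$. Any two points $u,v$ of this neighbourhood satisfy
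\begin{equation}\label{eq:position}
d(u,v)\le|t(u)-t(v)|+4r,\qquad d(x,y)\le t(v)+d(v,y)\le d(x,y)+2r.
\end{equation}
In particular, the neighbourhood contains at most $\beta$ points of $G$ with a given value of $t$, where $\beta$ is the number of $g\in G$ with $d(1,g)\le4r$.

We cut the cylinder into slices by the method of \cite{RS}. Let $R=6r$. The \emph{height} of $v\in\Cyl(x,y)$ is
\begin{align*}
H_{x,y}(v)={}&2\,\#\{u\in\Cyl(x,y)\mid d(u,v)>R\text{ and }t(u)<t(v)\}\\
&+\#\{u\in\Cyl(x,y)\mid d(u,v)\le R\}.
\end{align*}
It depends only on $x$, $v$ and the points $u$ of the cylinder with $t(u)\le t(v)+R$.

\begin{lemma}\label{lem:height}
Let $u,v\in\Cyl(x,y)$.
\begin{enumerate}
\item We have $H_{x,y}(v)+H_{y,x}(v)=2\,\#\Cyl(x,y)$.
\item If $H_{x,y}(u)\le H_{x,y}(v)$, then $t(u)\le t(v)+2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w\in\Cyl(x,y)$ and $d(w,v)>R$, then \eqref{eq:position} gives $|t(w)-t(v)|>2r$, and shows that $w$ is closer than $v$ to exactly one of $x$ and $y$. So every point of the cylinder contributes $2$ to the sum in the first assertion.

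For the second, suppose that $t(u)>t(v)+2R$. Every point $w$ that contributes to $H_{x,y}(v)$ satisfies $t(w)\le t(v)+R<t(u)-R$, so it contributes $2$ to $H_{x,y}(u)$. As $v$ contributes only $1$ to its own height, we get $H_{x,y}(u)>H_{x,y}(v)$.
\end{proof}

A \emph{slice} is a non-empty level set of $H_{x,y}$. Since $G$ is torsion free, it acts freely on the set of its non-empty finite subsets. So we can choose a point in each such subset, equivariantly. Let $v_1,\dots,v_{l-1}$ be the chosen points of the slices, in order of increasing height, and set $v_0=x$ and $v_l=y$. We call $(v_0,\dots,v_l)$ the \emph{sequence of $(x,y)$}. It depends equivariantly on $(x,y)$, and by Lemma~\ref{lem:height}(1) the sequence of $(y,x)$ is its reverse.

Let $S=\{g\in G\mid d(1,g)\le3R+1\}$, a finite symmetric set.

\begin{lemma}\label{lem:sequence}
The sequence of $(x,y)$ has the following properties.
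\begin{enumerate}
\item The points $v_1,\dots,v_{l-1}$ are distinct, and $t(v_i)\le t(v_j)+2R$ whenever $i\le j$.
\item If $i\le j\le k$, then $(v_i|v_k)_{v_j}\le5R$.
\item Each step $v_i^{-1}v_{i+1}$ belongs to $SP_jS$ for some $j\in\{0,\dots,p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Assertion 1.} Distinct slices are disjoint. The inequality is clear if $i=0$ or $j=l$, and otherwise follows from Lemma~\ref{lem:height}(2).

\textbf{Assertion 2.} By the first assertion and \eqref{eq:position}, we have $d(v_i,v_j)\le t(v_j)-t(v_i)+5R$, and likewise for $d(v_j,v_k)$. Also $d(v_i,v_k)\ge t(v_k)-t(v_i)$.

\textbf{Assertion 3.} Write $H=H_{x,y}$. Every point of height at most $H(x)$ is within $2R$ of $x$. By symmetry, every point of height at least $H(y)$ is within $2R$ of $y$. This settles the first and last steps, and the steps with $H(v_{i+1})\le H(x)$ or $H(v_i)\ge H(y)$.

For any other step we have $H(x)\le H(v_i)<H(v_{i+1})\le H(y)$, because no height lies strictly between $H(v_i)$ and $H(v_{i+1})$. For the same reason, there are two consecutive points $g,g'$ of $G$ on a geodesic $[x,y]$ with $H(g)\le H(v_i)$ and $H(g')\ge H(v_{i+1})$. By Lemma~\ref{lem:height}(2), both $t(v_i)$ and $t(v_{i+1})$ lie in $[t(g)-2R,t(g')+2R]$. So $v_i$ and $v_{i+1}$ are within $3R$ of the subsegment $[g,g']$. If this subsegment is an edge, then both points belong to $gS$. Otherwise it lies in the horoball attached along some coset $gP_j$. A path from $G$ to this horoball meets the coset, so both points belong to $gP_jS$.
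\end{proof}

Let $\cala$ be the disjoint union of the sets $S\times P_j\times S$ for $0\le j\le p$, with
\[\pi(b,h,b')=bhb',\qquad\overline{(b,h,b')}=(b'^{-1},h^{-1},b^{-1}).\]
The \emph{shape} of such a letter is $(b,j,b')$. For each element of $\bigcup_jSP_jS$, choose a letter with this value, compatibly with inversion. This is possible since $G$ has no element of order $2$, and $(1,1,1)$ is fixed by the involution. Let $c_\theta(x,y)$ be the word formed by the letters chosen for the steps of the sequence of $(x,y)$. It satisfies \eqref{eq:equivariance}. Our codes are the maps $c_\theta(x)=c_\theta(1,x)$. They satisfy (C3), because
\[|c_\theta(g)|\le\beta\,(d(1,g)+r+1)+1.\]

\subsection{Triangles}

\begin{lemma}\label{lem:rh-triangles}
The codes $c_\theta$ satisfy \emph{(C4)}.
\end{lemma}

\begin{proof}
A relation $ab=c$ defines a triangle with vertices $1,a,c$, so $N$ relations define $3N$ corners. Compute an integer $K\ge1$ such that
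\[3N\cdot\frac{2\beta e^{-\eta K}}{1-e^{-\eta}}<\frac1{12}.\]

\sub{Choice of $\theta$.} Consider the corner at $x$ of one of the triangles, with vertices $x,y,z$. Let $s=(y|z)_x$ and $t=d(x,\cdot)$. For $v\in G$, we have $(y|z)_v\ge s-t(v)$, so
\[|\rho_v(x,y)-\rho_v(x,z)|\le\rho_v(y,z)\le e^{-\eta(s-t(v))}.\]
Hence the values of $\theta$ for which $v$ belongs to exactly one of $\Cyl(x,y)$ and $\Cyl(x,z)$ form an interval of length at most $e^{-\eta(s-t(v))}$. For each value of $t(v)$, this interval is non-empty for at most $2\beta$ points $v$. Summing over all $v$ with $t(v)\le s-K$ and over all corners gives a total length less than $\frac1{12}$. So we can choose $\theta$ such that, at every corner, $\Cyl(x,y)$ and $\Cyl(x,z)$ agree on $\{t\le s-K\}$. The heights $H_{x,y}$ and $H_{x,z}$ then agree on $\{t\le s-K-R\}$.

\sub{Common prefixes.} Let $(v_0,\dots,v_l)$ be the sequence of $(x,y)$. Let $i$ be the largest index with $t(v_i)\le s-K-3R$, or $i=0$ if there is none. Note that $i<l$. Suppose that $i>0$. By Lemma~\ref{lem:height}(2), a point of either cylinder whose height is at most that of $v_i$ satisfies $t\le s-K-R$. It therefore belongs to both cylinders, with the same height. So the first $i$ slices of the two cylinders coincide, and the sequence of $(x,z)$ also begins with $v_0,\dots,v_i$. By symmetry, it defines the same index $i$. This gives a common prefix of $c_\theta(x,y)$ and $c_\theta(x,z)$.

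\sub{The remaining letters.} The corner at $y$ similarly defines a final part $v_j,\dots,v_l$ of the sequence of $(x,y)$, with $j>0$. If $j<l$, then $d(v_j,y)\le d(x,y)-s-K-3R$, so $t(v_j)\ge s+K+3R$. In all cases $i<j$, by Lemma~\ref{lem:sequence}(1). By \eqref{eq:position}, the points $v_k$ with $i<k<j$ satisfy
\[s-K-3R<t(v_k)<s+K+3R+2r.\]
They are distinct, so $j-i\le\beta(2K+7R)+1$. We take this bound as $\kappa(N)$. The common prefixes at the three corners, together with \eqref{eq:equivariance}, give the decompositions in (C4).
\end{proof}

\subsection{Certifying non-triviality}

Let $D=10R+6\delta+1$. By \eqref{eq:parabolic}, there is $D'\ge3D$ with the following property. If $a,a'$ are letters of the same shape whose values are at distance more than $D'$ from $1$, then
\begin{equation}\label{eq:large}
(\pi(a)|\pi(a'))_1\ge3D.
\end{equation}
Call a letter $a$ \emph{small} if $d(1,\pi(a))\le D'$, and \emph{large} otherwise. There are finitely many small letters, and we let each of them form a type. The large letters of a given shape also form a type. The involution permutes these types.

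\begin{lemma}\label{lem:rh-nontrivial}
Property \emph{(C2)} holds.
\end{lemma}

\begin{proof}
Let $\Lambda=\#\{g\in G\mid d(1,g)\le D\}+2$. Call a word \emph{admissible} if each of its subwords of length at most $2\Lambda$ has the same type as a subword of some $c_\theta(x)$. The types of admissible words form a regular language, as it is defined by forbidding finitely many subwords. We will show that an admissible word with trivial value has fewer than $\Lambda$ letters, all of them small. There are finitely many such words, and each is determined by its type. Removing their types therefore gives the required language $\calr$.

Let $a_1\cdots a_l$ be admissible, and let $v_i=\pi(a_1\cdots a_i)$. Set $i_0=0$, and let $i_{k+1}$ be the first index after $i_k$ with $d(v_{i_k},v_{i_{k+1}})\ge D$, as long as there is one. Let $i_n$ be the last index obtained, and set $x_k=v_{i_k}$. This cuts the word into $n$ \emph{blocks} and a \emph{tail}.

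The letters of the tail, and all letters of a block but the last, join points at distance less than $2D$. So they are small. A subword made of $\Lambda$ small letters is itself a subword of some $c_\theta(x)$. By Lemma~\ref{lem:sequence}(1), it cannot stay within $D$ of its starting point. Hence blocks have at most $\Lambda$ letters, and the tail has fewer than $\Lambda$. It remains to show that $v_l\ne1$ if $n\ge1$.

We claim that for $0<k<n$,
\begin{equation}\label{eq:corner}
(x_{k-1}|x_{k+1})_{x_k}\le5R+2\delta.
\end{equation}
The two blocks adjacent to $x_k$ have the same type as a subword of some $c_\theta(x)$. Place this subword in $G$ so that its vertex corresponding to $x_k$ is $x_k$, and let $x'_{k-1}$ and $x'_{k+1}$ be its endpoints. If the last letter of the second block is small, then $x'_{k+1}=x_{k+1}$. If it is large, then the two last letters start at the same point, within $D$ of $x_k$, and \eqref{eq:large} applies there. In both cases $(x_{k+1}|x'_{k+1})_{x_k}\ge D$. If the last letter of the first block is small, then $x'_{k-1}=x_{k-1}$. If it is large, then the vertices $w,w'$ that precede $x_k$ in the two words satisfy $(w|w')_{x_k}\ge3D$, and they are within $D$ of $x_{k-1}$ and $x'_{k-1}$ respectively. In both cases $(x_{k-1}|x'_{k-1})_{x_k}\ge D$. Lemma~\ref{lem:sequence}(2) and hyperbolicity now give
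\[5R\ge(x'_{k-1}|x'_{k+1})_{x_k}\ge\min\{D,(x_{k-1}|x_{k+1})_{x_k}\}-2\delta,\]
which proves \eqref{eq:corner}.

By induction on $k$, we deduce that $(x_0|x_{k+1})_{x_k}\le5R+3\delta$ for $0\le k<n$. Indeed, the inequality for $k-1$ gives
\[(x_0|x_{k-1})_{x_k}=d(x_{k-1},x_k)-(x_0|x_k)_{x_{k-1}}>5R+3\delta,\]
and we apply hyperbolicity and \eqref{eq:corner}. It follows that $d(x_0,x_{k+1})>d(x_0,x_k)$. So if $n\ge1$, then $d(1,x_n)\ge d(1,x_1)\ge D$. Since $d(x_n,v_l)<D$, we get $v_l\ne1$.
\end{proof}

\subsection{Short relations}

The groups $P_j$ are tame, so they have solvable word and conjugacy problems. We use the following facts, where $|\cdot|$ is the word length for our finite generating set.
\begin{enumerate}[label=(R\arabic*)]
\item The word problem in $G$ is solvable \cite{Far}. One can decide whether a given element of $G$ is conjugate into some $P_j$ \cite[Theorem~5.6]{Osi}, and if so a conjugator can be found by search.
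\item There is $\tau>0$ such that, if $g$ is not conjugate into any $P_j$, then the length of $g^m$ with respect to the generators and $P_1\cup\dots\cup P_p$ is at least $\tau|m|$ \cite[Theorem~4.25]{Osi}.
\item There is a constant $\lambda$ with the following property. Suppose that
\begin{equation}\label{eq:relation}
g_0h_1g_1\cdots h_\ell g_\ell=1,\qquad g_i\in G,\quad h_i\in P_{j_i},\quad j_i\ge1.
\end{equation}
Then either $|h_i|\le\lambda(\ell+\sum_k|g_k|)$ for all $i$, or there are $i<i'$ with $j_i=j_{i'}$ and $g_ih_{i+1}\cdots h_{i'-1}g_{i'-1}\in P_{j_i}$. This is the bound on isolated components of a cycle \cite[Lemma~2.27]{Osi}.
\end{enumerate}

\begin{lemma}\label{lem:rh-short}
Property \emph{(C1)} holds.
\end{lemma}

\begin{proof}
Each type is a finite or cofinite subset of a copy of some $P_j$, so it is defined by equations or inequations. The graph of the involution is defined by equations.

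We show by induction on $\ell$ that, for given $g_i$ and $j_i$, the relation \eqref{eq:relation} is a computable mixed formula in $h_1,\dots,h_\ell$. By (R1), we can list the finitely many solutions that satisfy the first alternative of (R3). This settles the case $\ell\le1$. For $i<i'$ with $j_i=j_{i'}$, the solutions that satisfy the second alternative are those for which there is $h\in P_{j_i}$ with
\[g_ih_{i+1}\cdots h_{i'-1}g_{i'-1}h^{-1}=1\qquad\text{and}\qquad g_0h_1\cdots g_{i-1}(h_ihh_{i'})g_{i'}\cdots h_\ell g_\ell=1.\]
These are relations of the form \eqref{eq:relation}, with $i'-i$ and $\ell-(i'-i)$ parabolic entries respectively. So the induction hypothesis applies to both.

Now consider the relation $\pi(a_1\cdots a_\ell)=g^m$, and fix the shapes of the letters. If $g=uhu^{-1}$ with $h\in P_j$, we obtain a relation of the form \eqref{eq:relation} with an additional entry $h^{-m}$. Otherwise (R2) gives a computable bound on $|m|$, and we take a disjunction over the possible values. By (R1), we can tell which case occurs.
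\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:relhyp}]
We have seen that the codes $c_\theta$ satisfy (C3). By Lemmas~\ref{lem:rh-triangles}, \ref{lem:rh-nontrivial} and~\ref{lem:rh-short}, they form a coding of $G$. So $G$ is tame by Theorem~\ref{thm:criterion}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $M$ be a free-by-cyclic group. We first assume that its monodromy is polynomially growing, and argue by induction on the degree $d$. The case $d=0$ is Corollary~\ref{cor:finite-order}.

For $d\ge1$, consider the tree given by Theorem~\ref{thm:aghw}(2). Its vertex stabilisers are tame, by Corollary~\ref{cor:finite-order} or by induction. Let $e$ be an edge with endpoint $v$. The group $M_e$ is abelian and non-trivial. By Theorem~\ref{thm:aghw}(3), its centraliser in $M_v$ is finitely generated. So is the centre of this centraliser, since every abelian subgroup of $M$ is generated by at most two elements. Hence $M_e$ is detectable in $M_v$ by Lemma~\ref{lem:detectable}, and $M$ is tame by Theorem~\ref{theo:tree}.

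In general, Theorem~\ref{thm:fbyz-relhyp} and the previous case show that $M$ is hyperbolic relative to finitely many tame subgroups. As $M$ is torsion free, it is tame by Theorem~\ref{theo:relhyp}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:fbyz} and~\ref{theo:orbits}]
Theorem~\ref{theo:fbyz} is Theorem~\ref{theo:main} for systems without parameters. For Theorem~\ref{theo:orbits}, let $s\in F\rtimes_\varphi\ZZ$ be such that $sus^{-1}=\varphi(u)$ for all $u\in F$. The set in the statement is the exponent set of the equation
\[w\big(s^{m_1}u_1(s^{-1})^{m_1},\dots,s^{m_k}u_k(s^{-1})^{m_k}\big)=1.\qedhere\]
\end{proof}

\section{Extensions to infinitely generated fibres and to \texorpdfstring{$3$}{3}-manifolds}\label{sec:extensions}

\begin{thm}\label{thm:infinite-rank}
Every finitely generated group of the form $F\rtimes\ZZ$, with $F$ free of arbitrary rank, is tame.
\end{thm}

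\begin{proof}
Such a group is torsion free. By a theorem of Linton \cite[Theorem~4.3]{Lin} (see also \cite[Section~12]{AGHW}), it is hyperbolic relative to a finite, possibly empty, family of free-by-cyclic subgroups with finitely generated fibres. Apply Theorems~\ref{theo:main} and~\ref{theo:relhyp}.
\end{proof}

Theorem~\ref{theo:3m} is a consequence of our last statement. We refer to \cite{AFW} for the prime and JSJ decompositions and for the geometrisation theorem.

\begin{thm}\label{thm:3m-tame}
If $N$ is as in Theorem~\ref{theo:3m}, then $\pi_1(N)$ is tame.
\end{thm}

\begin{proof}
Theorem~\ref{theo:tree}, with trivial edge groups, shows that a free product of tame groups is tame. So we may assume that $N$ is prime. By Corollary~\ref{cor:finite-order}, we may also assume that $\pi_1(N)$ is not virtually abelian. Then $N$ is irreducible, and by our hypothesis it is neither a closed Seifert manifold nor a $\mathrm{Sol}$ manifold. By geometrisation, three cases remain.

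\sub{Case 1: $N$ is hyperbolic of finite volume.} Then $\pi_1(N)$ is torsion free and hyperbolic relative to its cusp subgroups, which are isomorphic to $\ZZ^2$. So Theorem~\ref{theo:relhyp} applies.

\sub{Case 2: $N$ is a Seifert manifold with non-empty boundary.} The regular fibre generates an infinite cyclic normal subgroup $Z$ of $\pi_1(N)$. The quotient $V$ is the fundamental group of a $2$-orbifold with boundary, so it is virtually free. The manifold $N$ contains a horizontal surface \cite{Hat}, and hence fibres over the circle or the mirrored interval, transversely to the Seifert fibres. This gives a homomorphism from $\pi_1(N)$ to the infinite dihedral group $D_\infty$ that is injective on $Z$. The product map $\pi_1(N)\to V\times D_\infty$ is then injective, with image of finite index. So Proposition~\ref{prop:product} applies.

\sub{Case 3: the JSJ decomposition of $N$ is non-trivial.} Its pieces are hyperbolic manifolds or Seifert manifolds with boundary, so their groups are tame by the above. The manifold $N$ is not finitely covered by a torus bundle. Therefore, in the Bass--Serre tree, every segment of length greater than $4$ has trivial pointwise stabiliser (see \cite[Lemma~2.4]{WZ}, and \cite{CS} for manifolds with boundary).

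Each edge group is isomorphic to $\ZZ^2$, and is its own centraliser in the groups of the adjacent pieces. For a hyperbolic piece, this holds because cusp subgroups are malnormal. For a Seifert piece with hyperbolic base, it holds because boundary subgroups are malnormal in the group of the base. For the twisted interval bundle over the Klein bottle, the edge group has index $2$ in a group that is not abelian. So the edge groups are detectable by Lemma~\ref{lem:detectable}, and Theorem~\ref{theo:tree} shows that $\pi_1(N)$ is tame.
\end{proof}

\end{document}
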